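\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\fX}{\mathfrak X}
\newcommand{\ft}{\mathfrak t}
\newcommand{\e}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}
\newcommand{\cov}{\tau_{\rm cov}}

\title[Self-interacting walks on trees]{Scaling limits of ``true'' self-avoiding and other self-interacting walks on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ``true'' self-avoiding walk has a scaling limit on every sequence of trees that converges in the Gromov--Hausdorff--Prokhorov sense to a compact real tree with a measure of full support. The same holds for polynomially self-repelling and once-reinforced walks. For trees, this confirms the displacement exponent predicted in 1984 for the ``true'' self-avoiding walk on fractals; on a critical branching tree the exponent is $2/5$. We also show that the walk covers a uniform random tree with $N$ vertices in time of order $N^{5/4}$, and we identify the limit law. The proof extracts a joint Ray--Knight theorem from the scaling limit on $\Z$, transports it to the tree, and inverts it there.
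\end{abstract}

\maketitle

\section{Introduction and the main results}

Let $T$ be a locally finite tree with root $\rho$ and let $w:\Z_+\to(0,\infty)$ be bounded. The self-interacting walk $(X_k)_{k\ge0}$ on $T$ starts at $\rho$. Given its past, it leaves its current position through an edge $e$ with probability proportional to $w(j)$, where $j$ is the number of earlier crossings of $e$ in either direction. The choice $w(j)=e^{-\beta j}$, $\beta>0$, gives the ``true'' self-avoiding walk (TSAW) with bond repulsion. We also consider monotone weights such that
\begin{equation}\label{w}
1/w(j)=j^\alpha\left(1+2B/j+O(j^{-2})\right)\quad\text{as }j\to\infty,\qquad \alpha\ge0,\ B\in\R .
\end{equation}
These walks are called polynomially self-repelling if $\alpha>0$ and asymptotically free if $\alpha=0$. The second class contains the once-reinforced walk, for which $w(j)=1$ when $j\ge1$.

The TSAW goes back to \cite{APP83}. On $\Z$ the large scale behavior of all these walks is now understood:
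\begin{itemize}
\item[--] T\'oth \cite{T95,T96} proved generalized Ray--Knight theorems (GRKTs) for their local times;
\item[--] asymptotically free walks converge to Brownian motion perturbed at its extrema \cite{Dav96,KMP23};
\item[--] Kosygina and Peterson \cite{KP25} showed that the TSAW converges to the ``true'' self-repelling motion of \cite{TW98}, by inverting a \emph{joint} GRKT;
\item[--] this method was extended in \cite{KMMP26} to a class of walks on $\Z$ that includes the polynomially self-repelling ones, whose limit was also constructed in \cite{Yu26}.
\end{itemize}

The question of how the TSAW moves on a fractal is almost as old as the model. For a fractal of volume dimension $D$ and spectral dimension $d_s<2$, a Flory argument \cite{AR84} predicts that the displacement after $k$ steps is of order $k^\nu$, where
\begin{equation}\label{flory}
\nu=\frac{2d_s}{D(2+d_s)}.
\end{equation}
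On a tree with its graph metric one has $d_s=2D/(D+1)$, and \eqref{flory} becomes $\nu=2/(2D+1)$. To our knowledge, no limit theorem for the position of the TSAW has been proved on a fractal graph. The existing work on trees concerns recurrence and transience; see \cite{Ngu26} for the TSAW and \cite{CKS20} for the once-reinforced walk. Scaling limits on critical trees are known for the simple random walk \cite{Kes86,Cro08,ALW17} and for the linearly reinforced walk \cite{AA23}, which is a mixture of reversible Markov chains. No such representation is available here.

We show that a scaling limit on $\Z$ implies one on trees. Let $X^\Z$ be the walk on $\Z$ and let $\tau^\Z(m)$ be the time of its $m$-th step from $0$ to $1$. Let $F_k(m)$ be the number of steps from $k$ to $k+1$ during its first $m$ excursions to the right of $0$. We assume that the following holds for some sequence $b_n\to\infty$.
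\begin{enumerate}[label=(\Alph*)]
\item The processes $(n^{-1}X^\Z_{\fl{2nb_nt}})_{t\ge0}$ converge weakly to a continuous process.
\item For each $h>0$ the sequence $\tau^\Z(\ce{hb_n})/(nb_n)$ is tight, and $(F_{\fl{ns}}(\fl{hb_n})/b_n)_{s\ge0}$ converges weakly to $Y_h$. Here $Y_h$ starts at $h$ and is a fixed multiple of a fixed positive power of a squared Bessel process of dimension less than $2$, absorbed at $0$.
\item For each $K>0$, $\ \sup_n\max_{k\le Kn}E\big[(F_k(\fl{Kb_n})/b_n)^2\big]<\infty$.
\end{enumerate}
Weak convergence of processes always refers to the Skorokhod $J_1$ topology.

\begin{proposition}\label{prop:ex}
Assumptions {\rm (A)--(C)} hold for monotone weights satisfying \eqref{w}, with $b_n=n$. They hold for the TSAW with $Y_h$ an absorbed standard Brownian motion and
\[
b_n=\sigma\sqrt n,\qquad \sigma^2=\sum_{x\in\Z}x^2e^{-\beta x^2}\Big/\sum_{x\in\Z}e^{-\beta x^2}.
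\]
\end{proposition}

Let $(\cT,d,\rho,\mu)$ be a compact rooted real tree, not reduced to a point, with a finite measure $\mu$ of full support. Let $T_n$ be finite rooted trees. Give $T_n$ the graph distance divided by $n$, and let $\mu_n$ be the counting measure on its vertices divided by a number $V_n$. We write $T_n\to\cT$ for convergence in the rooted Gromov--Hausdorff--Prokhorov sense. We may then embed all the trees isometrically in one compact metric space $\cZ$, so that $T_n\to\cT$ in the Hausdorff distance, the roots converge, and $\mu_n\to\mu$ weakly.

\begin{theorem}\label{thm:main}
Assume {\rm (A)--(C)} and $T_n\to\cT$. Let $X^n$ be the walk on $T_n$ and put
\[
c_n=2b_nV_n,\qquad \cX_n(t)=X^n_{\fl{c_nt}} .
\]
Then $\cX_n$ converges weakly in $D([0,\infty),\cZ)$ to a continuous $\cT$-valued process $\fX$. The law of $\fX$ is given by \eqref{law} below. It depends only on $(\cT,d,\rho,\mu)$ and on the limit in {\rm (A)}.
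\end{theorem}

For the TSAW, it is natural to call $\fX$ the ``true'' self-repelling motion on $\cT$. There is no restriction on the degrees in $T_n$, and $\mu$ may be singular with respect to length. Thus the theorem applies to the Brownian and stable trees.

We turn to infinite trees. Local convergence means that the balls of radius $R$ around the roots converge in the above sense for all but countably many $R$. We write $|v|$ for the graph distance from $v$ to the root.

\begin{theorem}\label{thm:exp}
Assume {\rm (A)--(C)} with $b_n=bn^\gamma$, $\gamma>0$. Let $T$ be a random infinite rooted tree. Suppose that $T$, with distances divided by $n$ and counting measure divided by $n^D$, $D>0$, converges locally in law to a real tree with compact balls and a locally finite measure of full support. Put $\nu=1/(D+\gamma)$. Then, under the annealed law, $(k^{-\nu}|X_{\fl{kt}}|)_{t\ge0}$ converges weakly to a continuous process which is almost surely positive at each fixed $t>0$.
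\end{theorem}

For the TSAW $\gamma=1/2$, so $\nu=2/(2D+1)$, as predicted by \eqref{flory}. A critical finite variance branching tree conditioned to survive satisfies the hypothesis with $D=2$ \cite{Duq09}. This includes the incipient infinite cluster on a regular tree, and gives $\nu=2/5$, against $1/3$ for the simple random walk. The uniform spanning tree of $\Z^2$ satisfies it with $D=8/5$ \cite{BCK17,HS18}, which gives $\nu=10/21$.

Our last result concerns the first time $\cov$ by which all vertices have been visited. It needs two geometric conditions.
\begin{enumerate}[label=(G\arabic*)]
\item There are $C,\kappa$ such that, for all $n$ and $\e\in(0,1]$, $T_n$ is covered by $C\e^{-\kappa}$ balls of radius $\e n$ in the graph distance.
\item For $\mu$-a.e.\ $x$ and Lebesgue-a.e.\ $y\in[\rho,x]$, there are distinct points $z_i\in[\rho,y]$ tending to $y$ such that a segment of length $d(z_i,y)$ branches off $[\rho,x]$ at $z_i$.
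\end{enumerate}
Let $W$ be Brownian motion indexed by $\cT$, that is, the centered Gaussian process with $W(\rho)=0$ and $E(W(x)-W(y))^2=d(x,y)$. Under (G1) it has a continuous version.

\begin{theorem}\label{thm:cov}
Suppose that $T_n\to\cT$ and that {\rm (G1), (G2)} hold. Then for the TSAW on $T_n$,
\[
\frac{\cov}{2\sigma\sqrt n\,V_n}\Longrightarrow\int_{\cT}\big(W(x)-\min W\big)\,\mu(dx).
\]
In particular, on a critical Galton--Watson tree with offspring variance $\Sigma^2\in(0,\infty)$ conditioned to have $N$ vertices,
\[
N^{-5/4}\cov\Longrightarrow 2\sigma\sqrt{2/\Sigma}\int_0^1\big(Z_s-\min Z\big)\,ds ,
\]
where $Z$ is the head of the Brownian snake driven by a normalized Brownian excursion.
\end{theorem}

The last integral is the mean distance from the distinguished point of the Brownian map \cite{LG13}. For the simple random walk the corresponding cover time is of order $N^{3/2}$ \cite{Ald91,ACMM24}, and it is governed by the \emph{square} of the maximum of $W$ \cite{DLP12}.

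\begin{remark}
Our proofs use the absence of cycles throughout. We do not settle \eqref{flory} for fractals with loops, such as the Sierpi\'nski gasket, nor for the site repulsion used in the physics literature.
\end{remark}

The main idea comes from \cite{KP25}. An inverse local time is the area under a Ray--Knight curve, so a joint GRKT determines the walk at independent exponential times, a device introduced for a single time in \cite{T95}. Tightness follows when every long displacement must contain two inverse local times from a fixed finite mesh. That the limit need not be known in advance was shown on $\Z$ in \cite{KMMP26}. On a tree the area is an integral against $\mu$, and the curves are fields indexed by the tree. We build these fields from independent monotone maps attached to segments. We obtain the joint law of each map by running the argument of \cite{KP25} backwards, from the scaling limit on $\Z$ to the joint GRKT. As a result, no estimates on merge points are needed.

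The paper is organized as follows. Section~\ref{sec:prel} introduces the Ray--Knight fields and states the joint GRKT and the tightness result. Theorem~\ref{thm:main} is deduced from them in Section~\ref{sec:main}, and they are proved in Sections~\ref{sec:RK} and~\ref{sec:tight}. Section~\ref{sec:app} contains the proofs of Theorems~\ref{thm:exp} and~\ref{thm:cov}. Proposition~\ref{prop:ex} is proved in the appendix.

\section{Preliminaries, the joint GRKT and its consequences}\label{sec:prel}

\subsection{Discrete Ray--Knight fields}
We use Rubin's construction \cite{Dav90}, which was applied to trees in \cite{CKS20,Ngu26}. Write $p(v)$ for the parent of $v$, $u\preceq v$ if $u$ lies on the path $[\rho,v]$, and $u\wedge v$ for the most recent common ancestor. It is convenient to give the root an extra parent $p(\rho)$ and to start the walk there. We work with this \emph{planted} walk from now on. The extra vertex is not counted in $T$ and is identified with $\rho$ in $\cZ$.

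Take independent mean one exponential variables $\xi_{v,r},\xi'_{v,r}$ and define two clocks for each $v\in T$:
\[
D_v(m)=\sum_{r<m}\frac{\xi_{v,r}}{w(2r)},\qquad U_v(m)=\sum_{r<m}\frac{\xi'_{v,r}}{w(2r+1)} .
\]
List the times $U_u(j)$ and $D_v(m)$, for $j,m\ge1$ and $v$ a child of $u$, in increasing order. The walk leaves $u$ in this order, going to $p(u)$ for a time $U_u(j)$ and to $v$ for a time $D_v(m)$. While the walk is at $u$, the edge to $p(u)$ has been crossed an odd number of times and every other edge at $u$ an even number of times. Hence this rule gives the correct law. On a finite tree every edge is crossed infinitely often, because $w$ is bounded.

The construction has the following \emph{restriction property}: erasing the steps outside a subtree leaves the walk on that subtree. In particular, erasing the steps along the extra edge gives the original walk.

Let $N_t(v)$ be the number of steps from $p(v)$ to $v$ up to time $t$, and let $\tau(v,m)$ be the time of the $m$-th such step. For $v\ne\rho$ define
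\[
f_v(j)=\#\{m\ge1:\ D_v(m)<U_{p(v)}(j)\},\qquad j\ge0 .
\]
For $u\preceq v$, let $F_{u,v}$ be the composition of these non-decreasing maps along the path from $u$ to $v$, with $f_u$ excluded. Then $F_{u,v}(j)$ is the number of steps from $p(v)$ to $v$ during the first $j$ excursions into the subtree of $u$. Along a path the maps $f_v$ are i.i.d., so $F_{u,v}$ has the law of $F_{|v|-|u|}$. Maps at siblings are dependent, since they share a clock $U$. Put
\[
G_{u,v}(m)=\min\{j:\ F_{u,v}(j)\ge m\}.
\]

For $u\preceq y$ and every $t$,
\begin{equation}\label{sand}
F_{u,y}\big((N_t(u)-1)_+\big)\le N_t(y)\le F_{u,y}\big(N_t(u)\big),
\end{equation}
with equality on the right if $X_t$ is outside the subtree of $u$. The Ray--Knight field indexed by $(v,m)$ is $L_{v,m}(y)=N_{\tau(v,m)}(y)$, $y\in T$. It satisfies
\begin{equation}\label{area}
L_{v,m}(u)=G_{u,v}(m)\ \text{ for }u\preceq v,\qquad \tau(v,m)=2\sum_{y\in T}L_{v,m}(y)-|v|-1 .
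\end{equation}
The second identity holds because each step away from the root has been matched by a step back, except for one step on each edge of $[p(\rho),v]$.

\subsection{The joint GRKT}
Assumptions (A)--(C) are in force from now on. Assumption (B) describes one curve. Together with (A), it determines the joint law of several curves.

\begin{proposition}[Joint GRKT on $\Z$]\label{prop:Z}
For each $s\ge0$ there is a random non-decreasing right continuous map $\Phi_s:\R_+\to\R_+$, with $\Phi_0$ the identity, such that
\[
\big(F_{k_n}(\fl{h_ib_n})/b_n\big)_{i\le r}\Longrightarrow\big(\Phi_s(h_i)\big)_{i\le r}
\]
whenever $k_n/n\to s$ and $h_1,\dots,h_r\ge0$. For fixed $h\ge0$, the map $\Phi_s$ is a.s.\ continuous at $h$. For fixed $h>0$, the inverse $\Phi_s^{-1}(h)=\inf\{a:\Phi_s(a)>h\}$ is a.s.\ finite, positive and continuous at $h$.
\end{proposition}

For the TSAW, $\Phi_s$ is the flow of coalescing Brownian motions absorbed at $0$, by \cite{KP25}.

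We now define random variables $\Lambda_{x,h}(y)$, for $x,y\in\cT$ and $h>0$, through their finite dimensional laws. A finite set of points of $\cT$, together with the root and all their common ancestors $x\wedge y$, cuts the subtree that it spans into segments. Attach to each segment an independent copy of $\Phi_s$, where $s$ is its length. To compute $\Lambda_{x,h}(y)$, start with the value $h$ at $x$. Travel to $x\wedge y$, applying the inverse of the map of each segment passed. Then travel to $y$, applying the map of each segment passed.

\begin{theorem}[Joint GRKT on trees]\label{thm:RK}
Let $T_n\to\cT$. For finitely many $i$ and $j$, let $v_{n,i},y_{n,j}\in T_n$ converge to $x_i,y_j\in\cT$, and let $m_{n,i}/b_n\to h_i>0$. Then
\[
\big(L_{v_{n,i},m_{n,i}}(y_{n,j})/b_n\big)_{i,j}\Longrightarrow\big(\Lambda_{x_i,h_i}(y_j)\big)_{i,j}.
\]
\end{theorem}

The theorem shows that the above laws are consistent. Since it allows arbitrary convergent sequences, a diagonal argument shows that they depend continuously on the points. Hence $y\mapsto\Lambda_{x,h}(y)$ is continuous in probability. We take a measurable version and set
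\[
\ft_{x,h}=\int_\cT\Lambda_{x,h}(y)\,\mu(dy).
\]

\subsection{Consequences of the joint GRKT}

\begin{corollary}\label{cor:tau}
Jointly with the convergence in Theorem~\ref{thm:RK},
\[
\big(\tau(v_{n,i},m_{n,i})/c_n\big)_i\Longrightarrow(\ft_{x_i,h_i})_i .
\]
Moreover, $\ft_{x,h}<\ft_{x,h'}<\infty$ a.s.\ for $h<h'$, and $\ft_{\rho,h}\to\infty$ in probability as $h\to\infty$.
\end{corollary}

\begin{proof}
Let $L_n=L_{v_{n,i},m_{n,i}}/b_n$. The sequence $L_n(\rho)$ is tight. On $\{L_n(\rho)\le K\}$ we have $L_n(y)\le F_{\rho,y}(\fl{Kb_n})/b_n$ by \eqref{sand}. So (C) shows that $\int L_n^2\,d\mu_n$ is tight, and Fatou's lemma gives $\int\Lambda_{x_i,h_i}^2\,d\mu<\infty$ a.s.

Sample $r$ independent points from the normalized measure $\mu_n$, independently of the walk. Couple them over $n$ so that they converge a.s.\ to independent samples from the normalized $\mu$. By Theorem~\ref{thm:RK}, the averages of $L_n$ over the sample converge in law, jointly in $i$. Given the walk, such an average has variance at most $Cr^{-1}\int L_n^2\,d\mu_n$, and the same holds in the limit. Letting $r\to\infty$ gives the joint convergence of the integrals $\int L_n\,d\mu_n$. The first claim now follows from \eqref{area}, because $|T_n|/c_n\to0$.

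The field $\Lambda_{x,h'}(y)-\Lambda_{x,h}(y)$ is non-negative and tends to $h'-h$ in probability as $y\to x$. On the event that its integral vanishes, it vanishes a.s.\ for $\mu$-a.e.\ $y$. Such points $y$ are dense, so this event is null. Finally, $\Lambda_{\rho,h}(y)$ has the law of $Y_h(d(\rho,y))$, which tends to infinity in probability as $h\to\infty$.
\end{proof}

\begin{proposition}\label{prop:tight}
If $T_n\to\cT$, then $(\cX_n)$ is tight, and every subsequential limit is continuous.
\end{proposition}

The reason is as follows. On $\Z$, crossing a macroscopic segment takes macroscopic time, so it must add a macroscopic amount of local time at one of finitely many points of the segment. This conclusion does not involve the time parametrization, so it also holds on the tree. There, by Corollary~\ref{cor:tau}, accumulating that local time takes a time of order $c_n$.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

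We show that every subsequential limit $\fX$ of $(\cX_n)$ satisfies
\begin{equation}\label{law}
E\prod_{i=1}^k\int_0^\infty e^{-\theta_it}\phi_i(\fX(t))\,dt
=\int_{(\cT\times\R_+)^k}E\Big[e^{-\sum_i\theta_i\ft_{x_i,h_i}}\Big]\prod_{i=1}^k\phi_i(x_i)\,\mu(dx_i)\,dh_i
\end{equation}
for all $k\ge1$, $\theta_i>0$ and $\phi_i\in C(\cZ)$. In words, \eqref{law} gives the joint law of $\fX$ at independent exponential times.

\begin{lemma}\label{lem:occ}
Let $\theta>0$ and $\phi\in C(\cZ)$, and put $e_n(v,h)=\exp(-\theta\tau(v,\ce{hb_n})/c_n)$. Then, with a deterministic bound on the error,
\begin{equation}\label{occ}
\int_0^\infty e^{-\theta t}\phi(\cX_n(t))\,dt=\int_{T_n}\int_0^\infty\phi(v)\,e_n(v,h)\,dh\,\mu_n(dv)+o(1).
\end{equation}
Moreover,
\begin{equation}\label{tail}
\lim_{K\to\infty}\limsup_{n\to\infty}E\int_{T_n}\int_K^\infty e_n(v,h)\,dh\,\mu_n(dv)=0 .
\end{equation}
\end{lemma}

\begin{proof}
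The left side of \eqref{occ} is $c_n^{-1}\sum_{k\ge1}e^{-\theta k/c_n}\phi(X^n_k)+o(1)$. Each step goes from $p(v)$ to $v$ or from $v$ to $p(v)$, for a unique $v$. Replacing $\phi(p(v))$ by $\phi(v)$ costs $o(1)$ by uniform continuity. The $m$-th step from $v$ to $p(v)$ occurs between $\tau(v,m)$ and $\tau(v,m+1)$. So, for each $v$, the sums of $e^{-\theta k/c_n}$ over the two kinds of steps differ by at most $1$. Since $|T_n|/c_n\to0$, the left side equals
\[
\frac2{c_n}\sum_v\sum_{m\ge1}\phi(v)e^{-\theta\tau(v,m)/c_n}+o(1),
\]
which is \eqref{occ}.

For \eqref{tail}, fix $K'$ and let $t^*=\tau(\rho,\fl{K'b_n}+1)$. The pairs $(v,m)$ with $\tau(v,m)\ge t^*$ contribute at most $(2/\theta+o(1))e^{-\theta t^*/c_n}$. By Corollary~\ref{cor:tau}, this has small expectation if $K'$ is large. The other pairs have $m\le F_{\rho,v}(\fl{K'b_n})$, so they contribute at most
\[
\int\big(F_{\rho,v}(\fl{K'b_n})/b_n-K\big)_+\,\mu_n(dv).
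\]
By (C), the expectation of this integral is at most $C(K')/K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiply $k$ copies of \eqref{occ} and take expectations. The double integrals are bounded, so by \eqref{tail} we may restrict all $h_i$ to $(0,K]$, with an error that vanishes as $K\to\infty$. Couple samples from the normalized $\mu_n$ so that they converge a.s. Corollary~\ref{cor:tau} and bounded convergence show that the restricted integral converges to the right side of \eqref{law} restricted to $h_i\le K$. Letting $K\to\infty$ proves \eqref{law}.

By Proposition~\ref{prop:tight}, $\fX$ is continuous, and it takes values in $\cT$. The left side of \eqref{law} is the Laplace transform of the bounded continuous function $(t_1,\dots,t_k)\mapsto E\prod_i\phi_i(\fX(t_i))$. Hence \eqref{law} determines the law of $\fX$, and the whole sequence converges. The proof of Proposition~\ref{prop:Z} below shows that the laws of the $\Phi_s$ depend only on the limit in (A).

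It remains to remove the extra edge. This shifts a time $t$ by at most $2N_t(\rho)$. By Corollary~\ref{cor:tau}, $N_{\fl{c_nt}}(\rho)/b_n$ is tight. Also $b_n/c_n\to0$, because $\cT$ is not a point and so $V_n\to\infty$. Since the limit is continuous, the shift does not affect it.
\end{proof}

\section{Joint generalized Ray--Knight theorems}\label{sec:RK}

We use the following properties of $Y_h$, with $Y_0\equiv0$. For $s>0$, the law of $Y_h(s)$ is continuous in $h\ge0$ and has no atoms in $(0,\infty)$, and $Y_h(s)\to\infty$ in probability as $h\to\infty$.

\begin{proof}[Proof of Proposition~\ref{prop:Z}]
The case $s=0$ follows from (B), and $F_k(0)=0$. So let $s>0$ and $h>0$. We approximate $Z_n(h):=F_{k_n}(\fl{hb_n})/b_n$ by a continuous functional of the path $x_n(t)=n^{-1}X^\Z_{\fl{2nb_nt}}$.

For $a\in\{0,s\}$, let $\phi_{a,\e}$ be a continuous probability density with compact support in $(a,a+\e)$. For a path $x$ put
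\[
A_{a,\e}(x,t)=\int_0^t\phi_{a,\e}(x(r))\,dr .
\]
By time $t$ the edge $\{y-1,y\}$, $y\ge1$, has been crossed $2N_t(y)$ or $2N_t(y)-1$ times. Hence, locally uniformly in $t$,
\[
A_{a,\e}(x_n,t)=\frac1n\sum_{y\ge1}\phi_{a,\e}(y/n)\,\frac{N_{\fl{2nb_nt}}(y)}{b_n}+o(1).
\]
The times $t_n(h)=\tau^\Z(\fl{hb_n}+1)/(2nb_n)$ are tight. At the corresponding step of the walk, $N(y)=F_{y-1}(\fl{hb_n})$ for all $y\ge2$. Since the limit in (B) is continuous,
\begin{equation}\label{avg}
A_{0,\e}(x_n,t_n(h))+\e t_n(h)-h\to0,\qquad A_{s,\e}(x_n,t_n(h))-Z_n(h)\to0
\end{equation}
in probability, as $n\to\infty$ and then $\e\to0$.

Let $T_\e(x,h)$ be the unique $t$ with $A_{0,\e}(x,t)+\e t=h$, and put
\[
\Psi_\e(x,h)=A_{s,\e}(x,T_\e(x,h)).
\]
This functional is continuous at every continuous path $x$. Fix $\delta\in(0,h)$ and apply \eqref{avg} at $h\pm\delta$. With probability tending to $1$ in the same double limit, $t_n(h-\delta)<T_\e(x_n,h)<t_n(h+\delta)$, and therefore
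\[
Z_n(h-\delta)-\delta\le\Psi_\e(x_n,h)\le Z_n(h+\delta)+\delta .
\]
The variables $Z_n(h-\delta)\le Z_n(h)\le Z_n(h+\delta)$ are ordered, and their limit laws are close when $\delta$ is small. So they are close in probability. Thus $\Psi_\e(x_n,h)-Z_n(h)\to0$ in probability in the double limit. By (A), the vector $(\Psi_\e(x_n,h_i))_{i\le r}$ converges in law for each $\e$. Hence $(Z_n(h_i))_{i\le r}$ converges in law, and its limit depends only on $s$, the $h_i$ and the limit in (A).

The limit process is non-decreasing in $h$ and has the marginals of $Y_h(s)$, so it is continuous in probability. Let $\Phi_s$ be its right continuous version. It is a.s.\ continuous at each fixed $h\ge0$, with $\Phi_s(0)=0$ and $\Phi_s(\infty)=\infty$. Hence $0<\Phi_s^{-1}(h)<\infty$ for $h>0$. If $\Phi_s^{-1}$ jumps at $h$, then $\Phi_s(a)=h$ for some rational $a$. For fixed $h>0$ this has probability zero.
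\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:RK}]
The root, the given vertices of $T_n$ and their common ancestors cut the subtree they span into segments $[a,a']$ with $a\preceq a'$. By passing to a subsequence, we may assume that the combinatorial shape of this subtree is constant and that the lengths of the segments, divided by $n$, converge. All mutual distances converge. Hence, once the segments of zero limiting length are contracted, we obtain the corresponding subtree of $\cT$.

For a segment $[a,a']$, let $a^+$ be the child of $a$ on it, so that $F_{a,a'}=F_{a^+,a'}\circ f_{a^+}$. The maps $F_{a^+,a'}$ of different segments use disjoint sets of clocks and are independent. By Proposition~\ref{prop:Z} with $k_n=1$ and monotonicity,
\[
\max_{j\le Kb_n}|f_{a^+}(j)-j|/b_n\to0\quad\text{in probability, for every }K.
\]
So the dependence between siblings disappears in the limit. The rescaled maps $h\mapsto F_{a,a'}(\fl{hb_n})/b_n$ converge jointly to independent copies of $\Phi_s$, where $s$ is the limiting length of the segment. Segments with $s=0$ carry the identity. By Skorokhod's representation and monotonicity, we may assume that a.s.\ each map converges at all continuity points of its limit.

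Now let $j_n/b_n\to h$. Then $F_{a,a'}(j_n)/b_n\to\Phi_s(h)$ if $\Phi_s$ is continuous at $h$. Similarly $G_{a,a'}(j_n)/b_n\to\Phi_s^{-1}(h)$ if $h>0$ and $\Phi_s^{-1}$ is continuous at $h$. By \eqref{sand} and \eqref{area}, with $u=v\wedge y$,
\[
F_{u,y}\big(G_{u,v}(m)-1\big)\le L_{v,m}(y)\le F_{u,y}\big(G_{u,v}(m)\big).
\]
Here $G_{u,v}$ and $F_{u,y}$ are compositions of the maps of the segments from $v$ to $u$ and from $u$ to $y$, and no segment is used twice. So in the limit each map, or its inverse, is applied to an argument that is independent of it. The arguments of the inverses are positive. By Proposition~\ref{prop:Z}, every argument is a.s.\ a continuity point. Both bounds, divided by $b_n$, therefore converge a.s.\ to the value prescribed in the definition of $\Lambda$, simultaneously for all $i$ and $j$.
\end{proof}

\section{Tightness}\label{sec:tight}

\begin{lemma}\label{lem:cross}
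Let $a\preceq a'$ be vertices of $T_n$ at distance $k_n$, where $k_n/n\to s>0$. Given $K,\e_0>0$, there are $\eta>0$ and sets $S_n\subset[a,a']$ of bounded cardinality such that, for large $n$, the following holds with probability at least $1-\e_0$. If the walk visits both $a$ and $a'$ during $[t,t']$ and $N_{t'}(a)\le Kb_n$, then
\[
N_{t'}(z)-N_t(z)\ge3\eta b_n\quad\text{for some }z\in S_n .
\]
\end{lemma}

\begin{proof}
The statement concerns only the walk restricted to $[p(a),a']$. By the restriction property we may work on $\Z$, with $a=1$ and $a'=1+k_n$. By shrinking $[t,t']$, we may assume that the walk stays in $[a,a']$ during this interval. Put $\Delta(y)=N_{t'}(y)-N_t(y)$.

We have $t'<\tau^\Z(\fl{Kb_n}+1)$. By (A) and (B) there is $\delta>0$ such that, with probability at least $1-\e_0/3$, all the intervals under consideration have $t'-t\ge4\delta nb_n$. The edge $\{y-1,y\}$ is crossed at most $2\Delta(y)+1$ times during $[t,t']$. So on this event, for large $n$,
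\begin{equation}\label{low}
\sum_{a<y\le a'}\Delta(y)\ge\delta nb_n .
\end{equation}
By (B) there is $K'$ such that $\max_{a\le y\le a'}F_{a,y}(\fl{Kb_n})\le K'b_n$ with probability at least $1-\e_0/3$. We work on these two events.

Put $\eta=\delta/(15s)$ and $m_j=\fl{j\eta b_n}$. For $\e>0$, let $S_n$ be the set of points of $[a,a']$ whose distance from $a$ is a multiple of $\fl{\e n}$. Let $z(y)$ be the last point of $S_n$ in $[a,y]$, and set
\[
R(y)=\sum_{0\le j\le K'/\eta+2}\big|F_{z(y),y}(m_j)-m_j\big| .
\]
Let $r\le t'$. If $N_r(z(y))>0$, then $m_j<N_r(z(y))\le m_{j+1}$ for some $j$, and \eqref{sand} gives
\[
|N_r(y)-N_r(z(y))|\le2\eta b_n+R(y).
\]
This is also true if $N_r(z(y))=0$. So if $\Delta(z)<3\eta b_n$ for all $z\in S_n$, then $\Delta(y)\le7\eta b_n+2R(y)$ for all $y$. Together with \eqref{low}, this forces $\sum_yR(y)\ge\delta nb_n/4$ for large $n$.

The last event does not depend on $t$ and $t'$. By (B) and the uniform integrability given by (C), $\limsup_n\max_yE[R(y)]/b_n\to0$ as $\e\to0$. Markov's inequality shows that the event has probability less than $\e_0/3$ if $\e$ is small.
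\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Since $\cZ$ is compact, it suffices to show that for all $\e,t_0>0$,
\begin{equation}\label{mod}
\lim_{\delta\to0}\limsup_{n\to\infty}P\Big(\max_{t\le t'\le t_0c_n,\ t'-t\le\delta c_n}d_{T_n}(X^n_t,X^n_{t'})>\e n+1\Big)=0 ,
\end{equation}
where $d_{T_n}$ is the graph distance. Let $r=\fl{\e n/6}$. Consider the segments $[a,a']$ of length $r$, $a\preceq a'$, such that $|a'|$ is a multiple of $r$ and $a'$ has a descendant $r$ generations further from the root. Their number is bounded in $n$. Indeed, there are boundedly many possible values of $|a'|$, and for each value the descendants of distinct $a'$ are at least $2r$ apart. A path in $T_n$ of length greater than $\e n$ has a monotone part of length greater than $3r$, so it contains one of these segments.

By Corollary~\ref{cor:tau} we can choose $K_0$ so that $t_0c_n<\tau(\rho,\fl{K_0b_n}+1)$ with probability close to $1$. Up to this time, the count $N_t(v)$ at any $v$ is at most $F_{\rho,v}(\fl{K_0b_n})$, which is of order $b_n$ by (C). Apply Lemma~\ref{lem:cross} to each of the segments. We obtain $\eta>0$, $K_1<\infty$ and sets $S_n\subset T_n$ of bounded cardinality with the following property. With probability close to $1$, every interval $[t,t']\subset[0,t_0c_n]$ over which the walk moves by more than $\e n+1$ satisfies
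\[
N_t(z)+3\eta b_n\le N_{t'}(z)\le K_1b_n\quad\text{for some }z\in S_n.
\]
With $m_j=\fl{j\eta b_n}$, such an interval contains both $\tau(z,m_j)$ and $\tau(z,m_{j+1})$ for some $1\le j\le K_1/\eta$. Hence
\[
t'-t\ge\min_{z\in S_n}\ \min_{1\le j\le K_1/\eta}\big(\tau(z,m_{j+1})-\tau(z,m_j)\big).
\]
Every subsequence has a further subsequence along which the points of $S_n$ converge. Along it, by Corollary~\ref{cor:tau}, the right side divided by $c_n$ converges in law to a strictly positive variable. This proves \eqref{mod}.
\end{proof}

\section{Infinite trees and cover times}\label{sec:app}

\subsection{Proof of Theorem~\ref{thm:exp}}
Let $\cT$ be the limit tree. Its law is unchanged when distances are divided by an integer $a$ and the measure by $a^D$. In particular $\mu(\{\rho\})=0$ a.s. Let $M(R)<\infty$ be the least number of balls of radius $R$ that cover the ball of radius $4R$ around $\rho$. All the $M(a)$ have the same law, so $\liminf_{a\to\infty}M(a)<\infty$ a.s. By Skorokhod's representation, we may fix deterministic trees $T_n$ converging locally to a tree $\cT$ with these two properties. Here $c_n=2bn^{D+\gamma}$.

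Call $R'$ good if the balls of radius $R'$ converge. Theorem~\ref{thm:main} applies to these balls. The walk on $T_n$ agrees with the walk on such a ball until it reaches the boundary. Fix $t_0>0$. We claim that
\begin{equation}\label{exit}
\liminf_{R\to\infty}\limsup_{n\to\infty}P\Big(\max_{k\le t_0c_n}|X^n_k|\ge3Rn\Big)=0 .
\end{equation}

To prove this, run the walk on a ball of good radius $R'>4R$. By the restriction property, $\tau(\rho,m)$ is at least as large as it is on a fixed smaller good ball. So Corollary~\ref{cor:tau} provides $K$, independent of $R$, such that $\tau(\rho,\fl{Kb_n}+1)>2t_0c_n$ with probability close to $1$. To reach depth $3Rn$ before this time, the walk must enter a vertex at depth $\fl{Rn}$ that has a descendant at depth $\fl{3Rn}$. The descendants of distinct such vertices are at least $4Rn-2$ apart. Hence there are at most $M(R)$ such vertices when $n$ is large. Each of them is entered with probability $P(F_{\fl{Rn}}(\fl{Kb_n})>0)$. This is the probability that $X^\Z$ reaches $\fl{Rn}+1$ before $\tau^\Z(\fl{Kb_n}+1)$. By (A) and (B), its upper limit in $n$ tends to $0$ as $R\to\infty$. This proves \eqref{exit}.

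By \eqref{exit}, the processes $n^{-1}|X^n_{\fl{c_nt}}|$, $t\le t_0$, are approximated arbitrarily well in total variation by sequences that converge to continuous limits. So they converge to a continuous limit themselves. By \eqref{law} with $k=1$, the limit process on a ball spends zero time at $\rho$. Hence the limit on $\cT$ is a.s.\ positive for a.e.\ $t$.

Averaging over the trees gives annealed convergence along the time scales $c_n$. Since $c_{n+1}/c_n\to1$ and the limit is continuous, $(k^{-\nu}|X_{\fl{kt}}|)_{t\ge0}$ converges along all $k$. Its limit is then self-similar, so it is a.s.\ positive at every fixed $t>0$. \qed

\subsection{Proof of Theorem~\ref{thm:cov}}
The plan is to compute the Laplace transform of $\cov$ from \eqref{occ}. This requires the limit of a single field $L_{v,m}$ on the event that it has no zeros. Fix $v_n\to x$ and $m_n/b_n\to h>0$, and write $L=L_{v_n,m_n}$ and $\Lambda=\Lambda_{x,h}$. We call $[\rho,x]$ and $[\rho,v_n]$ the spines.

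\smallskip
\emph{Step 1: the limit field.} By the reflection principle, for a Brownian motion $B$,
\[
P(\Phi_s^{-1}(h)\le a)=P(Y_a(s)\ge h)=P(|h+B_s|\le a).
\]
So $\Lambda$ is a reflected Brownian motion along the spine, started from $h$ at $x$. Off the spine it continues as a tree-indexed Brownian motion absorbed at $0$. We realize it from $W'=h+W-W(x)$, by applying Skorokhod's reflection to $W'$ along the spine and using the increments of $W$, until absorption, off the spine. This version is continuous, and
\begin{equation}\label{free}
\{\min\Lambda>0\}=\{\min W'>0\},\qquad \Lambda=W'\ \text{ on this event.}
\end{equation}

\smallskip
\emph{Step 2: uniform convergence.} We claim that for all $p\ge2$ and $y,y'\in T_n$,
\begin{equation}\label{inc}
\|L(y)-L(y')\|_p\le C_p\big(d_{T_n}(y,y')^{1/2}+n^{1/8}\big).
\end{equation}
We may assume that $y\preceq y'$. The path $[y,y']$ consists of a part on the spine, one step leaving the spine, and a part off the spine; some of these may be absent. Along the first part, $L$ changes by applying a map $G$ to an argument independent of that map. Along the third part the same is true with a map $F$. Lemma~\ref{lem:mom} bounds both changes by $C_pd_{T_n}(y,y')^{1/2}$.

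Suppose that the step leaves the spine at $u$ and goes to $u'$. By \eqref{sand},
\[
|L(u')-L(u)|\le1+Q\,(1+L(u))^{1/4},\qquad Q=\sup_{j\ge0}\frac{|f_{u'}(j)-j|}{(1+j)^{1/4}} .
\]
By Lemma~\ref{lem:mom} with $k=1$, $E[Q^q]\le C_q\sum_j(1+j)^{-q/4}<\infty$ for $q>4$. The same lemma gives $\|L(u)\|_q\le C_q\sqrt n$. H\"older's inequality now yields \eqref{inc}.

By (G1), $T_n$ has a $2^{-i}n$-net with at most $C2^{i\kappa}$ points. For $2^{-i}n<1$ this net is all of $T_n$. Link each point of a net to a nearest point of the previous net, and take $p\ge\max(8\kappa,2)$. By \eqref{inc}, the largest increment of $L/b_n$ over the links at level $i$ has $L^p$ norm at most $C2^{i/8}(2^{-i/2}+n^{-3/8})$. The sum over the levels $i_0\le i\le\log_2n+1$ is at most $C(2^{-3i_0/8}+n^{-1/4})$. So $L/b_n$ is approximated uniformly by its values on a net of bounded size. Hence $\min L/b_n\Rightarrow\min\Lambda$, jointly with the convergence in Corollary~\ref{cor:tau}.

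\smallskip
\emph{Step 3: zeros.} Suppose that $x$ is as in (G2) and that $h$ is not an atom of $W(x)-\min W$. We claim that, a.s.\ on $\{\min\Lambda=0\}$, the field $\Lambda$ vanishes on a nondegenerate segment off the spine.

If $\Lambda$ has no zero on the spine, then $W'(y)<0$ for some $y$ off the spine. Absorption occurs strictly before $y$, and the claim follows. Otherwise, let $y$ be the first zero on the way from $x$ to $\rho$. Its law is absolutely continuous, so there are points $z_i\to y$ as in (G2). Beyond $y$, the field on the spine is a reflected Brownian motion started at $0$. By Blumenthal's law, $\Lambda(z_i)\le d(z_i,y)^{1/2}$ for infinitely many $i$, a.s. Given the field on the spine, for each such $i$ there is a fixed positive probability of absorption in the first half of the branch at $z_i$. These events are independent, so one of them occurs. The claim is proved.

By separability, for each $\e>0$ there are finitely many nondegenerate segments $[y_j,y_j']$ off the spine, with $y_j\preceq y_j'$, such that
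\[
P\big(\min\Lambda=0,\ \Lambda(y_j)>0\text{ for all }j\big)<\e .
\]
Approximate them by segments $[y_{n,j},y'_{n,j}]$ of $T_n$, which are off the spine for large $n$. Then $L(y'_{n,j})=F_{y_{n,j},y'_{n,j}}(L(y_{n,j}))$. By monotonicity and \eqref{abs},
\[
\limsup_nP\big(L(y_{n,j})\le\eta'b_n,\ L(y'_{n,j})>0\big)\le C_j\eta'
\]
for every $\eta'>0$. Combining these bounds with Step 2 gives
\[
\limsup_nP(0<\min L\le\eta b_n)\le\eta'\sum_jC_j+P\big(\min\Lambda\le\eta,\ \Lambda(y_j)\ge\eta'\text{ for all }j\big).
\]
Let $\eta\to0$, then $\eta'\to0$, then $\e\to0$. We find that the left side vanishes as $\eta\to0$. By Step 2 and \eqref{free}, for $\theta>0$,
\begin{equation}\label{one}
E\big[e^{-\theta\tau(v_n,m_n)/c_n};\ \min L>0\big]\to E\big[e^{-\theta\int W'd\mu};\ \min W'>0\big].
\end{equation}

\smallskip
\emph{Step 4: inversion.} We have $\tau(v,m)\ge\cov$ if and only if $\min L_{v,m}>0$. The proof of \eqref{occ} applies to the function $t\mapsto e^{-\theta t}\mathbf 1_{\{c_nt\ge\cov\}}$, whose total variation is at most $2$. It gives
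\[
\theta^{-1}e^{-\theta\cov/c_n}=\int_{T_n}\int_0^\infty e_n(v,h)\,\mathbf 1_{\{\min L_{v,\ce{hb_n}}>0\}}\,dh\,\mu_n(dv)+o(1).
\]
Take expectations. Use \eqref{tail}, and use \eqref{one}, which holds for $\mu(dx)\,dh$-a.e.\ $(x,h)$. Put $I=\int(W-\min W)\,d\mu$ and substitute $u=\min W'=h-W(x)+\min W$. We obtain
\[
\lim_n\theta^{-1}Ee^{-\theta\cov/c_n}=\int_\cT\mu(dx)\,E\int_0^\infty e^{-\theta(I+u\mu(\cT))}\,du=\theta^{-1}Ee^{-\theta I}.
\]
Thus $\cov/c_n\Rightarrow I$. As in Section~\ref{sec:main}, removing the extra edge changes $\cov$ by $o(c_n)$ in probability.

\smallskip
\emph{Step 5: Galton--Watson trees.} Take $n=\fl{2\sqrt N/\Sigma}$ and $V_n=N$. The trees converge in law to the tree coded by a normalized Brownian excursion \cite{Ald93}. On this tree, $W$ corresponds to the head $Z$ of the snake. The $1/3$-H\"older norms of the rescaled height functions are tight \cite{Mar20}, so (G1) holds with $\kappa=3$ and a tight random constant.

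Under It\^o's measure, the subtrees branching off the path to a $\mu$-typical point form a Poisson process, in which those of height at least $\e$ have rate $c/\e$ per unit length \cite{DLG05}. For a fixed $y$ on this path and each $i$, a subtree of height at least $2^{-i}$ is therefore attached at distance between $2^{-i-1}$ and $2^{-i}$ from $y$, on the side of the root, with a fixed positive probability. These events are independent. The Borel--Cantelli lemma and Fubini's theorem give (G2), and scaling transfers it to the normalized excursion. Along any subsequence we can apply Skorokhod's representation to the trees together with the constants in (G1), after extracting a further subsequence. The second statement then follows from the first. \qed

\appendix

\section{Verification of the assumptions}

\subsection{The TSAW}
Assumption (A) is the main theorem of \cite{KP25}. Assumption (B) is contained in \cite[Theorem 1 and Corollary 2]{T95}. That theorem also gives the convergence of the absorption points, so that
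\begin{equation}\label{abs}
\lim_nP\big(F_{\fl{ns}}(\fl{\eta b_n})>0\big)=P(Y_\eta(s)>0)\le\eta/\sqrt s .
\end{equation}
Assumption (C) follows from the next lemma, in which $G_k(m)=\min\{j:F_k(j)\ge m\}$.

\begin{lemma}\label{lem:mom}
For the TSAW, every $p\ge2$ and all $k,m\ge1$,
\[
\|F_k(m)-m\|_p+\|G_k(m)-m\|_p\le C_p\sqrt k .
\]
\end{lemma}

\begin{proof}
Let $f=F_1$, and let $\pi$ be the probability on $\Z$ proportional to $e^{-\beta x^2}$. By \cite[Lemma 1]{T95} and \cite[Appendix A]{KP25}, for $j\ge1$,
\[
P(f(j)-j=x)\le\pi(x)/\pi(0),\qquad \sum_x|P(f(j)-j=x)-\pi(x)|\le Ce^{-2cj}.
\]
By the Cauchy--Schwarz inequality, the drift $\delta(j)=Ef(j)-j$ satisfies $|\delta(j)|\le Ce^{-cj}$. Also $\delta(0)=0$.

We use an exponential test function, as in \cite{T95}. As $j\to\infty$, $Ee^{-c(f(j)-j)}\to\sum_x\pi(x)e^{-cx}>1$. Put $g(j)=Ae^{-cj}$ for $j\ge1$ and $g(0)=A'\ge A$. If $A$ is large, then
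\[
Eg(f(j))-g(j)\ge|\delta(j)|
\]
for all large $j$. Since $P(f(j)=0)>0$ for every $j$, the inequality holds for all $j$ once $A'$ is large. Consequently $H=\sum_{i\ge0}|\delta(F_i(m))|$ has mean at most $A'$, for every $m$. The Markov property then gives $EH^q\le q!\,(A')^q$ for integer $q$. Now $F_k(m)-m$ is the sum of a term bounded by $H$ and a martingale whose increments have uniformly bounded moments. Burkholder's inequality gives the bound on $F_k$.

Since $G_k(m)\le j$ if and only if $F_k(j)\ge m$, for integer $x\ge1$ we have
\[
P(|G_k(m)-m|>x)\le2\sup_jP(|F_k(j)-j|\ge x).
\]
The bound on $G_k$ follows from the bound on $F_k$ with $p+1$ in place of $p$.
\end{proof}

\subsection{Weights satisfying \eqref{w}}
Assumption (A) is proved in \cite{KMP23} for $\alpha=0$ and in \cite{KMMP26} for $\alpha>0$. Assumption (B), with $Y_h$ a multiple of a squared Bessel process, is T\'oth's GRKT together with the convergence of the inverse local times \cite[Theorems 1A, 1B and their corollaries]{T96}; for $\alpha>0$ see also \cite{KMMP26}. It remains to prove (C).

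Put $\psi(m)=\sum_{r<m}1/w(2r)$, which is of order $m^{\alpha+1}$, and $\vartheta=\alpha/(\alpha+1)$. Let $D,U$ be independent clocks as in Section~\ref{sec:prel}, and let $J(t)$ be the number of $m\ge1$ with $D(m)\le t$. Then $\psi(J(t))-t$ is a martingale, with predictable quadratic variation
\[
\int_0^t\frac{dr}{w(2J(r))}\le C\int_0^t\big(1+\psi(J(r))\big)^{\vartheta}\,dr .
\]
By Jensen's inequality, $E\psi(J(t))^2\le t^2+C(1+t)^{1+\vartheta}$. Now $F_1(j)$ has the law of $J(U(j))$. Since $w$ is monotone, $|EU(j)-\psi(j)|\le Cj^\alpha$. Also $\operatorname{Var}U(j)\le Cj^{2\alpha+1}$, and $j^{2\alpha+1}$ is of order $\psi(j)^{1+\vartheta}$. Therefore
\[
E\psi(F_1(j))^2\le\psi(j)^2+C\big(1+\psi(j)^2\big)^{1-\chi},\qquad \chi=\frac1{2(\alpha+1)} .
\]
Let $y_k=1+E\psi(F_k(m))^2$. The Markov property and Jensen's inequality give $y_{k+1}\le y_k+Cy_k^{1-\chi}$, so $y_{k+1}^\chi\le y_k^\chi+C$. Hence
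\[
\|F_k(m)\|_2\le\|F_k(m)\|_{2(\alpha+1)}\le Cy_k^\chi\le C(1+m+k).
\]
This is (C) with $b_n=n$, and Proposition~\ref{prop:ex} is proved. \qed

\end{document}
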